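\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,dsfont,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathbf V}
\newcommand{\Sq}{\mathbf S}
\newcommand{\PS}{\boldsymbol\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathds 1_{#1}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[equation]{Problem}

\title[Multilinear polynomial ergodic Hilbert transforms]{Multilinear polynomial ergodic Hilbert transforms\\ and vector-valued twisted paraproducts}
\author{Claude}
\date{Autonomous unpublished manuscript}

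\begin{document}

\begin{abstract}
Let $T_1,\dots,T_k$ be commuting invertible measure-preserving transformations of a $\sigma$-finite measure space, and let $P_1,\dots,P_k$ be integer polynomials of distinct positive degrees. We prove that the symmetric partial sums of
\[
\sum_{n\ne0}\frac1n f_1\big(T_1^{P_1(n)}x\big)\cdots f_k\big(T_k^{P_k(n)}x\big)
\]
converge almost everywhere and in norm, and obey maximal and variational inequalities, whenever $f_i\in L^{p_i}$ with $1<p_i<\infty$ and $\sum_i 1/p_i\le1$. In particular, the corresponding discrete multilinear singular Radon transforms are bounded. This solves a problem of Kosz, Mirek, Peluse, Wan and Wright.

The main new tool is an estimate for $k$-linear twisted paraproducts with coefficients in $D$-dimensional spaces, with a loss of only $D^\eps$. We also settle a second problem of the same authors by showing that the Ionescu--Wainger theorem for canonical fractions does not hold with a uniform constant.
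\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{A brief history}
In 1955 Cotlar \cite{Cot} found a singular integral companion to Birkhoff's theorem: the series $\sum_{n\neq0}f(T^nx)/n$, summed symmetrically, converges almost everywhere. Along polynomial orbits, the theorem on averages is due to Bourgain \cite{B1}. The singular integrals were bounded on all $\ell^p$, $1<p<\infty$, by Ionescu and Wainger \cite{IW}, and variational estimates for their truncations were obtained by Mirek, Stein and Trojan \cite{MST}.

In the multilinear setting, Bergelson \cite{Ber} asked whether the averages
\begin{equation}\label{eq:av}
A_N(f_1,\dots,f_k)(x)\coloneqq\frac1N\sum_{n=1}^N\prod_{i=1}^kf_i\big(T_i^{P_i(n)}x\big)
\end{equation}
converge almost everywhere for commuting transformations and integer polynomials. After bilinear results of Bourgain \cite{B2} and of Krause, Mirek and Tao \cite{KMT}, this was proved for polynomials of distinct degrees by Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}. They left the singular integral side of their theory open; see \cite[Section~1.8]{KMPWW}.

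\begin{problem}[Kosz--Mirek--Peluse--Wan--Wright]\label{prob}
Suppose that the transformations commute and the polynomials have distinct degrees. Do the mean, pointwise, maximal and variational ergodic theorems survive when $\frac1N\sum_{n=1}^N$ in \eqref{eq:av} is replaced by $\sum_{0<|n|\le N}\frac1n$? Which $\ell^p$ bounds hold for the untruncated operator on $\Z^k$?
\end{problem}

We show that all four theorems survive, for every $k$ and throughout the range of exponents in the main theorem of \cite{KMPWW}, and that the untruncated operator is bounded in the same range.

\subsection{Multilinear singular integrals}
For linear polynomials, the bilinear Hilbert transform was bounded by Lacey and Thiele \cite{LT}, and Demeter \cite{Dem} proved pointwise convergence of its ergodic version. Recent preprints of OpenAI treat the triangular and trilinear Hilbert transforms with $L^3$ inputs \cite{OA1,OA2}.

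In the presence of curvature, most of what is known concerns the real line. For a single flow see Li \cite{Li}, Hu and Lie \cite{HL}, and the recent work of Guo, Li and Zhan \cite{GLZ} on moment curves. For two commuting flows see Christ, Durcik and Roos \cite{CDR}, and for three see Durcik, Fraccaroli and Roos \cite{DFR}. With commuting flows, the low frequencies give rise to the twisted paraproduct. Kova\v c \cite{Kov} bounded its bilinear form from $L^{p_1}\times L^{p_2}$ to $L^p$ for $p<2$, using Bernicot's fiberwise Calder\'on--Zygmund decomposition \cite{Bern} for part of the range.

On the integers, Dong and Meng \cite{DM} proved $\ell^2\times\ell^2\to\ell^{1+\eps}$ bounds for a class of bilinear operators of this kind. To our knowledge, no bound with H\"older scaling was available even for $\sum_{n\ne0}f(x-n)g(x-n^2)/n$. It is such bounds that transfer to measure-preserving systems.

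\subsection{Statement of the main results}
Throughout, $k\ge2$, and $P_1,\dots,P_k\in\Z[\mathrm n]$ have degrees $1\le d_1<\dots<d_k$. Exponents $p_1,\dots,p_k,p$ are called \emph{admissible} if
\[
1<p_1,\dots,p_k<\infty\qquad\text{and}\qquad\frac1p=\frac1{p_1}+\dots+\frac1{p_k}\le1.
\]
Let $K\in C^1(\R\setminus\{0\})$ be odd, with $|K(t)|\le|t|^{-1}$ and $|K'(t)|\le|t|^{-2}$. The main example is $K(t)=1/t$. Writing $f=(f_1,\dots,f_k)$, set
\[
H_N(f)(x)\coloneqq\sum_{0<|n|\le N}K(n)\prod_{i=1}^kf_i\big(T_i^{P_i(n)}x\big).
\]
The variation norm $\V^r$ is defined in Section~\ref{sec:not}.

\begin{theorem}\label{thm:main}
Let $T_1,\dots,T_k$ be commuting invertible measure-preserving transformations of a $\sigma$-finite measure space $X$. Let $p_1,\dots,p_k,p$ be admissible and let $f_i\in L^{p_i}(X)$.
\begin{enumerate}[label={\rm(\roman*)}]
\item \emph{(Mean convergence)} $H_N(f)$ converges in $L^p(X)$ as $N\to\infty$.
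\item \emph{(Pointwise convergence)} $H_N(f)$ converges almost everywhere as $N\to\infty$.
\item \emph{(Maximal inequality)} $\|\sup_N|H_N(f)|\|_p\lesssim\prod_i\|f_i\|_{p_i}$.
\item \emph{(Variational inequality)} If $r>2$, and consecutive elements of $\D\subset[1,\infty)$ have ratio at least $\lambda>1$, then
\[
\big\|\V^r(H_N(f):N\in\D)\big\|_p\lesssim_{r,\lambda}\prod_i\|f_i\|_{p_i}.
\]
\end{enumerate}
\end{theorem}

Two special cases deserve mention.
\begin{enumerate}[label={\arabic*.}]
\item For the shifts on $\Z^k$, we find that $\sum_{n\ne0}K(n)\prod_if_i(x-P_i(n)e_i)$ is bounded from $\prod_i\ell^{p_i}(\Z^k)$ to $\ell^p(\Z^k)$. This completes the solution of Problem~\ref{prob}.
\item For a single shift on $\Z$, we obtain, for instance, that $\sum_{n\ne0}f(x-n)g(x-n^2)/n$ maps $\ell^2\times\ell^2$ to $\ell^1$.
\end{enumerate}

Our second result concerns one of the main tools of \cite{KMPWW}. Let $\mathcal R_{\le N}\subset\Q/\Z$ be the set of fractions with denominator at most $N$. The Ionescu--Wainger theorem for this set (Theorem~\ref{thm:IW} below) was proved there with the constant $N^{C\log\log\log N/\log\log N}$. For the original Ionescu--Wainger fractions Tao \cite{Tao} obtained a constant independent of $N$, and \cite[Section~1.8]{KMPWW} asks whether the same is possible for $\mathcal R_{\le N}$. It is not. With the multiplier notation of Section~\ref{sec:not}, we have the following.

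\begin{theorem}\label{thm:lower}
Let $q\in(1,\infty)\setminus\{2\}$. There are $c>0$ and arbitrarily large $N$ such that, for all sufficiently small $\vartheta>0$,
\[
\big\|T^{\mathcal R_{\le N}}[\eta(\cdot/\vartheta)]\big\|_{\ell^q(\Z)\to\ell^q(\Z)}\ge N^{c/\log\log N}.
\]
\end{theorem}

Thus the upper bound in \cite{KMPWW} is sharp apart from the triple logarithm.

\subsection{Reduction to the integer shift system}
For each integer $s\ge0$, let $\kappa_s\colon\R\to\C$ be supported in $\{1/4\le|t|\le1\}$, with total variation at most $1$ and $\int\kappa_s=0$. For functions on $\Z^k$ define
\[
H^s(f)(x)\coloneqq\sum_{n\in\Z}2^{-s}\kappa_s(2^{-s}n)\prod_{i=1}^kf_i(x-P_i(n)e_i).
\]

\begin{theorem}\label{thm:Z}
For admissible exponents and $r>2$ we have, uniformly in $(\kappa_s)$,
\[
\Big\|\V^r\Big(\sum_{s\le S}H^s(f):S\ge0\Big)\Big\|_{\ell^p(\Z^k)}\lesssim\prod_i\|f_i\|_{\ell^{p_i}(\Z^k)}.
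\]
\end{theorem}

The kernels may carry arbitrary signs. If $H^s$ is a multiple of the difference of the averages over $(2^{s-1},2^s]$ and $(2^{s-2},2^{s-1}]$, and the signs are constant, then the sum telescopes and we recover the dyadic variational inequality of \cite{KMPWW}. Theorem~\ref{thm:Z} says that this inequality holds unconditionally.

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:Z}]
By Calder\'on's transference principle (see \cite{Cal} and the proof of \cite[Proposition~3.2]{KMT}), Theorem~\ref{thm:Z} also holds on $X$. Up to a constant factor, it applies to the odd functions
\[
\kappa_s(t)=2^sK(2^st)\ind{2^{s-1}<|2^st|\le N_s},\qquad N_s\in[2^{s-1},2^s].
\]
The choice $N_s=2^s$ gives (iv) along the powers of two. A general choice bounds the $L^p(\ell^r)$ norm of $(H_{N_s}-H_{2^{s-1}})_s$. Since $\D$ has $O_\lambda(1)$ points in each dyadic block, (iv) follows.

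For $2^{s-1}\le N\le2^s$, the difference $|H_N(f)-H_{2^{s-1}}(f)|$ is dominated by the averages $A_{2^s}(|f_1|,\dots,|f_k|)$ along $P_i(n)$ and along $P_i(-n)$. So (iii) follows from (iv) and the maximal ergodic theorem of \cite{KMPWW}.

By (iv), $H_N(f)$ converges almost everywhere along $\{2^{n/m}:n\ge0\}$ for every $m\ge1$. If the $f_i$ are bounded, the oscillation between consecutive large points of this set is $O(1/m)$, which gives (ii). The general case follows by density and (iii). Dominated convergence then gives (i).
\end{proof}

\subsection{Overview of the proof}
The multilinear circle method of \cite{KMPWW} removes the minor arcs. On the major arcs with denominators near $2^l$, it produces an arithmetic operator $\G$ of norm $O(2^{-cl})$. The difficulty is to keep this gain while summing over infinitely many scales. The critical terms have the form
\begin{equation}\label{eq:model}
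\sum_t\G\big(dX_1(t),X_2(t),\dots,X_k(t)\big),
\end{equation}
where $X_i$ is essentially a martingale in the $i$-th coordinate. This is a $k$-linear twisted paraproduct with the coefficient $\G$. The martingales have different filtrations, so stochastic integration does not apply. Their $r$-variation is bounded only for $r>2$, so Young integration does not apply either.

Since $\G$ essentially acts on boxes of $D=2^{O(l)}$ points, it is enough to bound \eqref{eq:model} for an arbitrary $D$-dimensional coefficient with a loss of $D^\eps$. This is Theorem~\ref{thm:para}, and its proof has three parts.
\begin{enumerate}[label={\arabic*.}]
\item A first order expansion, as in the theory of rough paths \cite{Ly,Gub}, replaces all but one of $X_2,\dots,X_k$ by step functions.
\item Sums with step functions, and sums with two square summable factors, are treated by a Rademacher--Menshov argument. As in the norm interchanging argument of \cite{KMPWW}, we work on small boxes with a variation exponent close to $2$.
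\item The error made in replacing the last factor by a step function is not small. We control it by an energy inequality, based on Kova\v c's telescoping of box norms \cite{Kov}, whose main term is dimension free and is accessible to part~2.
\end{enumerate}

\subsection{Final remarks and open problems}
This paper does not settle Bergelson's question for polynomials with repeated degrees. The degrees enter through the multilinear Weyl inequality, which is false in the form used here when two of them coincide. For recent progress on linear iterates of one transformation, see \cite{OA3}. We also leave the following open.

\begin{problem}
Does Theorem~\ref{thm:main} hold for all linearly independent polynomials? Does it hold for polynomials of distinct degrees when $T_1,\dots,T_k$ generate a nilpotent group?
\end{problem}

\section{Notation and useful tools}\label{sec:not}

\subsection{Basic notation}
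We write $[k]=\{1,\dots,k\}$ and $e(z)=e^{2\pi\mathrm iz}$, and $q'$ is the exponent conjugate to $q$. The letters $c$ and $C$ denote small and large positive constants. Implicit constants may depend on $k$, the polynomials, the exponents and $\eps$.

Fix a smooth even function $\eta$ with $\ind{[-1/4,1/4]}\le\eta\le\ind{(-1/2,1/2)}$. The Fourier transform on $\Z$ is $\sum_xf(x)e(x\xi)$. For a finite set $\Sigma\subset\R/\Z$ and a function $\mathfrak m$ supported in $(-1/2,1/2)$, let $T^\Sigma[\mathfrak m]$ be the operator with multiplier $\sum_{\theta\in\Sigma}\mathfrak m(\xi-\theta)$. We abbreviate $T^{\{\theta\}}$ to $T^\theta$ and $T^0$ to $T$. A subscript $i$ means that the operator acts in the $i$-th variable of $\Z^k$. The norm of $\mathfrak m$ as a multiplier on $L^q(\R)$ is denoted by $\|\mathfrak m\|_{M^q}$.

\subsection{Variational norms}
For a finite sequence $a=(a(t))$, put $da(t)=a(t)-a(t-1)$ and $a^-(t)=a(t-1)$, and let $\PS a$ be the sequence of its partial sums. Set
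\[
\Sq(a)\coloneqq\Big(\sum_t|a(t)|^2\Big)^{1/2},\qquad
\V^r(a)\coloneqq\sup_t|a(t)|+\sup_{t_0<\dots<t_J}\Big(\sum_{j=1}^J|a(t_j)-a(t_{j-1})|^r\Big)^{1/r}.
\]
On vector-valued sequences these act coordinatewise, unless stated otherwise. All our bounds are uniform in the length of the sequence, except where the length appears explicitly, so they extend to infinite sequences by monotone convergence. We use the elementary facts
\begin{gather}
\V^r(ab)\lesssim\sup|a|\,\V^r(b)+\sup|b|\,\V^r(a),\label{eq:prod}\\
\V^r(\PS a)\lesssim\sup\Big\{\Big|\sum_th(t)a(t)\Big|:\V^{r'}(h)\le1\Big\},\label{eq:lin}
\end{gather}
and Young's inequality \cite{You},
\begin{equation}\label{eq:young}
\Big|\sum_ta(t-1)\,db(t)\Big|\lesssim_{\sigma,\rho}\V^\sigma(a)\V^\rho(b)\qquad\text{if }\tfrac1\sigma+\tfrac1\rho>1.
\end{equation}
The Rademacher--Menshov inequality \cite[Lemma~2.5]{MSZ} and Khintchine's inequality give, for any $n$ functions $g(t)$ and $1\le q<\infty$,
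\begin{equation}\label{eq:RM}
\|\V^2(\PS g)\|_q\lesssim\log(2n)\sup_{|\epsilon_t|\le1}\Big\|\sum_t\epsilon_tg(t)\Big\|_q.
\end{equation}

\subsection{Martingales}
We use the inequalities of Doob and Burkholder, and L\'epingle's inequality \cite{Lep}: for $\rho>2$ and $1<q<\infty$, the martingale $X$ generated by $F$ satisfies $\|\V^\rho(X)\|_q\lesssim\|F\|_q$.

Let $\mathsf E_n$ be the operator of averaging over the dyadic intervals of length $2^n$ in $\Z$. Then, uniformly in $\lambda\in[1/2,1]$,
\begin{equation}\label{eq:JSW}
\big\|\Sq\big(T[\eta(\lambda2^n\,\cdot)]f-\mathsf E_nf:n\ge1\big)\big\|_q\lesssim\|f\|_q,\qquad1<q<\infty.
\end{equation}
On $\R$ this is the square function estimate of Jones, Seeger and Wright \cite{JSW}. To pass to $\Z$, extend $f$ to a step function. This changes the $n$-th term by an operator of norm $O(2^{-n})$.

\subsection{Two theorems from the multilinear circle method}
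Here $A_N$ is the average \eqref{eq:av} for the shifts $x\mapsto x-e_i$ on $\Z^k$.

\begin{theorem}[Multilinear Weyl inequality {\cite[Theorem~6.1]{KMPWW}}]\label{thm:weyl}
Let $k\ge1$ and let the exponents be admissible. There is $c>0$ with the following property. Let $N,Q\ge1$. Suppose that, for some $i$, we have $f_i\in\ell^2$ and the Fourier transform of $f_i$ in the $i$-th variable vanishes within distance $QN^{-d_i}$ of $\mathcal R_{\le Q}$. Then
\[
\|A_N(f)\|_p\lesssim(Q^{-c}+N^{-c})\prod_i\|f_i\|_{p_i}.
\]
\end{theorem}

\begin{theorem}[Ionescu--Wainger theorem {\cite[Theorem~3.3]{KMPWW}}]\label{thm:IW}
Let $p_*$ be a positive even integer, $p_*'\le q\le p_*$, $\eps>0$ and $N\ge1$. If $\mathfrak m$ is supported in $\{|\xi|\le(2p_*N^{p_*})^{-1}\}$, then
\[
\|T^{\mathcal R_{\le N}}[\mathfrak m]\|_{\ell^q\to\ell^q}\lesssim N^\eps\|\mathfrak m\|_{M^{p_*}}.
\]
\end{theorem}

For bounded $N$, Theorem~\ref{thm:IW} follows from the sampling principle of \cite{MSW}.

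\section{A lower bound in the Ionescu--Wainger theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $X$ be large, and let $Q$ be the product of the primes in $(X,2X]$. There are $\simeq X/\log X$ such primes, and $\log Q\simeq X$. Let $\Pi_N$ be the projection on $L^q(\Z/Q\Z)$ onto the characters with reduced denominator at most $N$, and put $M=\max_{N\le Q}\|\Pi_N\|$.

If $N\le Q$ and $\vartheta<Q^{-2}$, then $T^{\mathcal R_{\le N}}[\eta(\cdot/\vartheta)]$ has a summable kernel and acts on $Q$-periodic functions as $\Pi_N$. Truncating such functions to long intervals shows that its norm is at least $\|\Pi_N\|$. So it suffices to bound $M$ from below.

Put $\tau=\pi/\ln X$, and let $U$ multiply each character with denominator $n$ by $n^{\mathrm i\tau}$. Summation by parts gives $\|U\|\le(1+\tau\ln Q)M$. By the Chinese remainder theorem, $U$ is the tensor product, over the primes $\ell\mid Q$, of the operators $\E+\ell^{\mathrm i\tau}(I-\E)$ on $L^q(\Z/\ell\Z)$. Here $\E$ denotes the mean, and $\ell^{\mathrm i\tau}=-1+O(1/\log X)$.

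Take a real step function $g$ on $[0,1]$ with $\int g=0$ and $\int g^3\ne0$. The operator $2\E-I$ sends $1+\delta g$ to $1-\delta g$, and
\[
\|1-\delta g\|_q^q-\|1+\delta g\|_q^q=-\tfrac13q(q-1)(q-2)\,\delta^3\!\int g^3+O(\delta^4).
\]
This is positive for a small $\delta$ of suitable sign. Discretizing $g$, we see that each tensor factor has norm at least $1+c$ when $X$ is large. Testing on a product function gives
\[
M\gtrsim X^{-1}(1+c)^{cX/\log X}\ge Q^{c'/\log\log Q}.
\]
The maximizing $N\le Q$ tends to infinity with $X$, because $\|\Pi_N\|\le N^2$. Since $\log N/\log\log N$ is eventually increasing, the theorem follows.
\end{proof}

\section{Vector-valued twisted paraproducts}\label{sec:para}

Fix $d\ge1$, on which the constants in this section may depend. For $i\in[k]$, let $n_i(0)\ge\dots\ge n_i(T)\ge0$ be integers with consecutive differences at most $d$. Let $\E_t^i$ denote $\mathsf E_{n_i(t)}$ acting in the $i$-th variable of $\Z^k$. Put $\Delta^i_t=\E^i_t-\E^i_{t-1}$, and write $\E^iF$ for the martingale $(\E^i_tF)_{0\le t\le T}$. Note that
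\begin{equation}\label{eq:reg}
\E_t^iu\le2^d\,\E^i_{t-1}u\qquad\text{for }u\ge0.
\end{equation}
The $\ell^q$ norm on $\C^D$ is denoted by $|\cdot|_q$. Functions $\Z^k\to\C^D$ are identified with functions on $\Z^k\times[D]$, and $\|\cdot\|_q$ refers to the latter space.

\begin{theorem}\label{thm:para}
Let $r>2$ and $\eps>0$, and let $p_1,\dots,p_k,p$ be admissible. Assume that $D=1$ or that $\min_ip_i\ge2$. Let $B\colon(\C^D)^k\to\C^D$ be $k$-linear, with
\begin{equation}\label{eq:B}
|B(g_1,\dots,g_k)|_p\le\prod_i|g_i|_{p_i}.
\end{equation}
Then, for all functions $F_i,X_i(0),\dots,X_i(T)\colon\Z^k\to\C^D$,
\[
\big\|\V^r\big(\PS B(dX_1,X_2,\dots,X_k)\big)\big\|_p\lesssim D^\eps\prod_i\Big(\|F_i\|_{p_i}+\|\Sq(X_i-\E^iF_i)\|_{p_i}\Big).
\]
\end{theorem}

\subsection{Finite-dimensional estimates}
The first lemma involves no martingales.

\begin{lemma}\label{lem:fd}
Let $1\le q_0,\dots,q_k\le\infty$ and $\eps>0$. There is $\rho\in(2,3)$ with the following property. Let $\beta$ be a multilinear form with $|\beta(g_0,\dots,g_k)|\le\prod_i|g_i|_{q_i}$, and let $h_0,\dots,h_k$ be finite sequences in $\C^D$.
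\begin{enumerate}[label={\rm(\roman*)}]
\item If $S\subseteq\{0,\dots,k\}$ and $\#S\ge2$, then
\[
\Big|\sum_t\beta(h_0(t),\dots,h_k(t))\Big|\lesssim D^\eps\prod_{i\in S}|\Sq(h_i)|_{q_i}\prod_{i\notin S}|\V^\rho(h_i)|_{q_i}.
\]
\item If each $h_i$ with $i\ne1$ changes its value fewer than $n$ times, then
\[
\Big|\sum_t\beta(h_0(t),dh_1(t),h_2(t),\dots,h_k(t))\Big|\lesssim(Dn)^\eps\prod_i|\V^\rho(h_i)|_{q_i}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
At the cost of a small power of $D$, we may assume that all the $q_i$ are finite.

Suppose that a sequence $h$ takes the successive values $a_1,\dots,a_n$, so that $h(t)=a_{j(t)}$ with $j$ nondecreasing. Put $a_0=0$. Let $g_{\nu,b}=a_{2^\nu b}-a_{2^\nu(b-1)}$ for odd $b$, and $g_{\nu,b}=0$ for even $b$. Then
\begin{equation}\label{eq:binary}
h(t)=\sum_{0\le\nu\le\log_2n}g_{\nu,\lfloor j(t)/2^\nu\rfloor},\qquad\Big(\sum_b|g_{\nu,b}|^2\Big)^{1/2}\lesssim n^{1/2-1/\rho}\V^\rho(h).
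\end{equation}

To prove (ii), expand each $h_i$ with $i\ne1$ in this way, and fix the indices $\nu$. Then $h_i(t)=g_{i,b_i(t)}$ with $b_i$ nondecreasing. Take independent random signs $\epsilon_{i,b}$, and put $w_t=\prod_{i\ne1}\epsilon_{i,b_i(t)}$. The sum in (ii) is the expectation of $\beta(G_0,\dots,G_k)$, where
\[
G_1=\sum_tw_t\,dh_1(t),\qquad G_i=\sum_b\epsilon_{i,b}\,g_{i,b}\quad(i\ne1).
\]
The times $t$ that give the same monomial $w_t$ form an interval, and there are at most $kn$ such intervals. Thus $G_1$ is a Rademacher chaos of degree $k$, and the square function of its coefficients is $O(n^{1/2-1/\rho}\V^\rho(h_1))$. By Khintchine's inequality for chaoses and Minkowski's inequality, every moment of $|G_i|_{q_i}$ is controlled by the $\ell^{q_i}$ norm of the corresponding square function. H\"older's inequality now gives (ii) with the factor $(n^{1/2-1/\rho}\log2n)^{k+1}$. This is $O(n^\eps)$ when $\rho$ is close to $2$.

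To prove (i), relabel so that $1\in S$. Assume first that each $h_i$ with $i\notin S$ changes value fewer than $n$ times. Repeat the argument with $G_1=\sum_tw_th_1(t)$, and with $b_i(t)=t$ and $g_{i,t}=h_i(t)$ for $i\in S\setminus\{1\}$. The monomials $w_t$ are now distinct. We obtain (i) with the same factor in $n$.

In general, put $\delta=D^{-k-1}$. For $i\notin S$, hold each coordinate $a$ of $h_i$ constant until it has moved by more than $\delta\V^\rho(a)$, then reset it, and continue. This does not increase $\V^\rho$, and the new vector sequence changes value at most $D\delta^{-3}$ times. The form $\beta$ has $D^{k+1}$ coefficients, each of modulus at most $1$, and $\sum_t\prod_{i\in S}|a_i(t)|\le\prod_{i\in S}\Sq(a_i)$ for scalar sequences. So the error made by the replacement is acceptable. Taking $\rho$ close enough to $2$ finishes the proof.
\end{proof}

Now let $B$ satisfy \eqref{eq:B} for some admissible exponents. For $S\subseteq[k]$ write
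\[
\mathcal N_S=\prod_{i\in S}|\Sq(h_i)|_{p_i}\prod_{i\in[k]\setminus S}|\V^\rho(h_i)|_{p_i}.
\]
Apply Lemma~\ref{lem:fd} to the form $g_0\cdot B(g_1,\dots,g_k)$. By \eqref{eq:lin} and duality, for $r>2$ and sequences of length $T$, we get
\begin{align}
|\V^r(\PS B(h_1,\dots,h_k))|_p&\lesssim D^\eps\mathcal N_S&&\text{if }\#S\ge2,\label{eq:diag}\\
|\Sq(B(h_1,\dots,h_k))|_p&\lesssim D^\eps\mathcal N_S&&\text{if }\#S\ge1,\label{eq:sq}\\
|\V^r(\PS B(dh_1,h_2,\dots,h_k))|_p&\lesssim(DT)^\eps\mathcal N_\emptyset.\label{eq:short}
\end{align}

\subsection{An energy inequality}
In this subsection all functions are real and finitely supported, and $|\cdot|$ is the Euclidean or Hilbert--Schmidt norm. The variation of a sequence of matrices is computed with this norm.

\begin{lemma}\label{lem:energy}
Let $A\ge1$ and $\lambda>0$. Let $G,U(t)\colon\Z^k\to\R^D$ and $H(t)\colon\Z^k\to\R^{D\times D}$ satisfy
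\[
|U(t)|,\,|H(t)|\le A,\qquad\E_t^2U(t)=U(t),\qquad\E^1_t|U(t)|^2\le\lambda^2.
\]
Put $\hat U(t)=U(t-1)+\Delta_t^2G$. Then
\begin{align*}
\sum_{t=1}^T\big\|\Delta_t^1(H(t)U(t-1))\big\|_2^2
\le{}&\sum_{t=1}^T\Big(\big\|\E_t^1(H(t)\hat U(t))\big\|_2^2-\big\|\E_t^1(H(t)U(t))\big\|_2^2\Big)\\
&+C\lambda A^2\big(\|\V^1(H)\|_1+\|G\|_2^2\big).
\end{align*}
\end{lemma}

\begin{proof}
Put $H(T+1)=0$ and
\[
c_t=\big\langle\E_t^1(H(t)U(t-1)),\,\E^1_t(H(t)\Delta^2_tG)\big\rangle.
\]
The $t$-th term on the left equals $\|\E_t^1(H(t)U(t-1))\|_2^2-\|\E^1_{t-1}(H(t)U(t-1))\|_2^2$. Expanding a square gives
\[
\|\E_t^1(H(t)U(t-1))\|_2^2\le\|\E_t^1(H(t)\hat U(t))\|_2^2-2c_t.
\]
So the left side exceeds the first sum on the right by at most
\[
2\sum_{t=1}^T|c_t|+\sum_{t=1}^T\Big(\|\E_t^1(H(t)U(t))\|_2^2-\|\E_t^1(H(t+1)U(t))\|_2^2\Big).
\]
In each term of the last sum, the two functions are bounded by $A\lambda$, and their difference has $L^1$ norm at most $A\|H(t)-H(t+1)\|_1$. Hence this sum is $O(\lambda A^2\|\V^1(H)\|_1)$.

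It remains to bound $c_t$. Call the first two variables $x$ and $y$, and suppress the others. Let $\mu_t$ be the measure that sums over $\Z^k$ and averages an extra variable $x'$ over the dyadic interval of length $2^{n_1(t)}$ containing $x$. For a matrix function $H$, put $K_H(x,x',y)=H(x',y)^{\mathsf T}H(x,y)$. Then
\[
c_t=\int\Delta_t^2G(x',y)\cdot K_{H(t)}(x,x',y)\,U(t-1)(x,y)\,d\mu_t.
\]
As a function of $y$, the tensor $\Delta_t^2G(x',y)\otimes U(t-1)(x,y)$ is fixed by $\Delta_t^2$. So we may replace $K_{H(t)}$ by $\Delta_t^2K_{H(t)}$. By the Cauchy--Schwarz inequality and \eqref{eq:reg},
\begin{equation}\label{eq:ct}
|c_t|\le2^{d/2}\lambda\,\|\Delta^2_tG\|_2\,\|\Delta_t^2K_{H(t)}\|_{L^2(\mu_t)}.
\end{equation}

We now telescope as in \cite{Kov}. Put $\Theta_H(a,b)=\|\E_b^2K_H\|_{L^2(\mu_a)}^2$. Summing over the dyadic rectangles $I\times J$ with sides $2^{n_1(a)}$ and $2^{n_2(b)}$, we have
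\begin{align*}
\Theta_H(a,b)&=\sum_{I\times J}|I||J|\;\E_{x,x'\in I}\big|\E_{y\in J}H(x',y)^{\mathsf T}H(x,y)\big|^2\\
&=\sum_{I\times J}|I||J|\;\E_{y,y'\in J}\big|\E_{x\in I}H(x,y)H(x,y')^{\mathsf T}\big|^2,
\end{align*}
where $\E_{x\in I}$ denotes an average and the second line follows from the cyclicity of the trace. The second line shows that $\Theta_H(a,b)$ is nondecreasing in $a$. Hence
\[
\|\Delta_t^2K_H\|^2_{L^2(\mu_t)}=\Theta_H(t,t)-\Theta_H(t,t-1)\le\Theta_H(t,t)-\Theta_H(t-1,t-1).
\]
Take $H=H(t)$ and sum over $t$. This gives
\[
\sum_t\|\Delta_t^2K_{H(t)}\|_{L^2(\mu_t)}^2\le\sum_t\big|\Theta_{H(t)}(t,t)-\Theta_{H(t+1)}(t,t)\big|\le4A^3\sum_t\|H(t)-H(t+1)\|_1.
\]
By \eqref{eq:ct}, we conclude that $\sum_t|c_t|\lesssim\lambda A^{3/2}\|\V^1(H)\|_1^{1/2}\|G\|_2$.
\end{proof}

The lemma holds with any $i\ne1$ in place of $2$.

\subsection{A restricted type estimate}
The next proposition is the core of the paper. It allows a small loss in the ratios of the measures of the sets, which interpolation will remove.

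\begin{proposition}\label{prop:rest}
Let $r>2$ and $\eps>0$. Let $1<q_0<\infty$ and $2<q_1,\dots,q_k<\infty$, with $\sum_{i=0}^k1/q_i=1$. Let $B$ be a real $k$-linear map with $|g_0\cdot B(g_1,\dots,g_k)|\le\prod_{i=0}^k|g_i|_{q_i}$. Let $E_0,\dots,E_k\subset\Z^k\times[D]$ be finite and nonempty, and put $R=\max_{i,j}\#E_i/\#E_j$. Let $F_i$ be real with $|F_i|\le\ind{E_i}$, and put $X_i=\E^iF_i$. Write
\[
\Lambda(h,Z_2,\dots,Z_k)=\sum_{t=1}^T\int_{\Z^k}h(t-1)\cdot B\big(dX_1(t),Z_2(t-1),\dots,Z_k(t-1)\big).
\]
Then there is $E_0'\subseteq E_0$ with $\#E_0'\ge\#E_0/2$ such that, for all real $h$ with $\V^{r'}(h)\le\ind{E_0'}$,
\[
|\Lambda(h,X_2,\dots,X_k)|\lesssim(DR)^\eps\prod_{i=0}^k|E_i|^{1/q_i}.
\]
\end{proposition}

\begin{proof}
Both sides scale in the same way when counting measure is multiplied by a constant. We normalize it so that $\max_i|E_i|=1$. Then $\prod_i|E_i|^{1/q_i}\ge1/R$, so errors of size $O(1/R)$ are acceptable. Until $E_0'$ is defined, let $h$ be any real sequence with $\V^{r'}(h)\le\ind{E_0}$.

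\smallskip\noindent\textbf{Step 1. Pointwise approximation.}
For a scalar sequence $a$ and $m\ge1$, define $a^m$ as follows. Put $a^m(-1)=0$. Put $a^m(t)=a(t)$ if $|a(t)-a^m(t-1)|>2^{-m}$, and $a^m(t)=a^m(t-1)$ otherwise. Then $|a-a^m|\le2^{-m}$ and $\V^\rho(a^m)\lesssim\V^\rho(a)$, and $a^m$ has $O((2^m\V^\rho(a))^\rho)$ jumps. Hence
\begin{equation}\label{eq:Vsigma}
\V^\sigma(a^m)\lesssim2^{m(\rho/\sigma-1)}\V^\rho(a)^{\rho/\sigma},\qquad1\le\sigma\le\rho.
\end{equation}
Apply this construction to $h,X_2,\dots,X_k$ at each point of $\Z^k\times[D]$. The resulting sequences are bounded by $1$. The jumps of $X_i^m$ are increments of a martingale between successive stopping times, and each exceeds $2^{-m}$ in modulus. Also $\Sq(dh^m)\lesssim\ind{E_0}$. Therefore
\begin{equation}\label{eq:V1}
\sum_t\|dX_i^m(t)\|_2^2\le1,\qquad\|\V^1(X_i^m)\|_1+\|\V^1(h^m)\|_1\lesssim2^m.
\end{equation}

\smallskip\noindent\textbf{Step 2. First order expansion.}
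Put
\[
\Lambda_m=\sum_{i=2}^k\Lambda(h^m,X_2^m,\dots,X_{i-1}^m,X_i,X_{i+1}^m,\dots,X_k^m)-(k-2)\Lambda(h^m,X_2^m,\dots,X_k^m).
\]
This tends to $\Lambda(h,X_2,\dots,X_k)$ as $m\to\infty$. We claim that
\begin{equation}\label{eq:taylor}
|\Lambda_{m+1}-\Lambda_m|\lesssim D^{k+1}2^{-cm}.
\end{equation}
Expanding $B$ in coordinates, we may assume for this purpose that $D=1$ and that $B$ is the product. Then $\Lambda_m=\sum_t\int(h^mQ_m(X))(t-1)\,dX_1(t)$, where
\[
Q_m(Z)=\sum_{\#S\le1}\ \prod_{i\in S}(Z_i-X_i^m)\prod_{i\notin S}X_i^m
=\prod_iZ_i-\sum_{\#S\ge2}\ \prod_{i\in S}(Z_i-X_i^m)\prod_{i\notin S}X_i^m
\]
and all indices lie in $\{2,\dots,k\}$. Let $U_i=X_i-X_i^{3m}$. Since $Q_m$ is affine,
\[
h^{m+1}Q_{m+1}(X)-h^mQ_m(X)=P+\sum_{i=2}^kJ_iU_i,
\]
where
\[
P=h^{m+1}Q_{m+1}(X^{3m})-h^mQ_m(X^{3m}),\qquad J_i=h^{m+1}\prod_{j\ne i}X_j^{m+1}-h^m\prod_{j\ne i}X_j^m.
\]

Consider $P$ first. By the second formula for $Q_m$, it is the sum of $(h^{m+1}-h^m)\prod_iX_i^{3m}$ and of products having two factors of size $O(2^{-m})$. Choose $r'<\sigma<2<\rho<\min(3,\sigma')$. Interpolation between $\V^{r'}$ and the supremum norm gives $\V^\sigma(h^{m+1}-h^m)\lesssim2^{-m(1-r'/\sigma)}\ind{E_0}$. So, by \eqref{eq:prod} and \eqref{eq:Vsigma},
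\[
\V^\sigma(P)\lesssim2^{-m(1-r'/\sigma)+3km(\rho/\sigma-1)}\ind{E_0}\prod_{i=2}^k(1+\V^\rho(X_i))^3.
\]
The power of $2$ is at most $2^{-cm}$ when $\sigma$ and $\rho$ are close enough to $2$. By \eqref{eq:young} and the inequalities of H\"older and L\'epingle, $P$ contributes $O(2^{-cm})$.

By the Cauchy--Schwarz inequality, $J_iU_i$ contributes at most
\[
\Big(\sum_t\big\|\Delta_t^1\big(J_i(t-1)U_i(t-1)\big)\big\|_2^2\Big)^{1/2}.
\]
Apply Lemma~\ref{lem:energy} with $H=J_i^-$, $U=U_i$, $G=F_i$ and $\lambda=2^{-3m}$. Here $|H|\lesssim2^{-m}$ and $\|\V^1(H)\|_1\lesssim2^m$, so the error term in the lemma is $O(2^{-2m})$. Moreover $\hat U(t)=U_i(t)+dX_i^{3m}(t)$, where $|U_i|\le\lambda$ and the nonzero jumps exceed $\lambda$. So the main term is at most
\[
C2^{-2m}\sum_t\big(2\lambda\|dX_i^{3m}(t)\|_1+\|dX_i^{3m}(t)\|_2^2\big)\le3C2^{-2m}\sum_t\|dX_i^{3m}(t)\|_2^2\lesssim2^{-2m}.
\]
This proves \eqref{eq:taylor}. Returning to general $D$, we fix $m$ with $2^m\le(2DR)^C$ and
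\[
|\Lambda(h,X_2,\dots,X_k)-\Lambda_m|\lesssim1/R.
\]

\smallskip\noindent\textbf{Step 3. Approximation on rectangles.}
Let $\lambda=(2DR)^{-C'}$, where $C'$ is large and will be chosen in Step~5. For $i\ge2$, define a vector-valued sequence $X_i^\flat$ as follows. Put $X_i^\flat(-1)=0$. Put $X_i^\flat(t)=X_i(t)$ at the points of $\Z^k$ where
\[
\E_t^1|X_i(t)-X_i^\flat(t-1)|_2^2>\lambda^2,
\]
and $X_i^\flat(t)=X_i^\flat(t-1)$ elsewhere. We call the first alternative a \emph{reset}. By induction on $t$, the indicator of the reset set is fixed by both $\E_t^1$ and $\E_t^i$. In particular, the resets occur at stopping times for $X_i$. Hence
\begin{equation}\label{eq:flat}
\|\Sq(dX_i^\flat)\|_{q}\lesssim|E_i|^{1/q},\qquad1<q<\infty.
\end{equation}
The case $q=2$ shows that the number of resets has integral $O(\lambda^{-2})$.

For $v\in\Z^k$, let $N(v)$ be the total number of changes of the vector sequences $X_i^m$ and $X_i^\flat$, $2\le i\le k$, at $v$. By \eqref{eq:V1}, $\int N\lesssim2^{2m}+\lambda^{-2}$. So there is $n=(2DR)^{O(1)}$ such that the set
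\[
E_0'=E_0\setminus\big(\{N\ge n\}\times[D]\big)
\]
contains at least half of $E_0$. This set does not depend on $h$. From now on we assume $\V^{r'}(h)\le\ind{E_0'}$.

The vector sequence $h^m$ changes value $O(D2^{2m})$ times. Apply Lemma~\ref{lem:fd}(ii) at each $v$, followed by the inequalities of H\"older and L\'epingle. Whenever each $Z_i$ is $X_i^m$ or $X_i^\flat$, this gives
\[
|\Lambda(h^m,Z_2,\dots,Z_k)|\lesssim(DR)^\eps\prod_{i=0}^k|E_i|^{1/q_i}.
\]
By symmetry, it remains to bound
\[
\Lambda'\coloneqq\Lambda(h^m,U,X_3^m,\dots,X_k^m),\qquad U\coloneqq X_2-X_2^\flat.
\]

\smallskip\noindent\textbf{Step 4. Weights.}
For $v\in\Z^k$ and $f,g\in\R^D$, put
\[
b_{v,t}(f,g)=h^m(t-1)\cdot B\big(f,g,X_3^m(t-1),\dots,X_k^m(t-1)\big),
\]
with all sequences evaluated at $v$. Let $f_j,g_j$ be finitely many finitely supported functions, and let $t_1\le t_2\le\cdots$. Selecting or repeating terms of a sequence does not increase its variation. So Lemma~\ref{lem:fd}(i), with $S=\{1,2\}$, gives
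\[
\Big|\sum_j\int b_{v,t_j}(f_j(v),g_j(v))\,dv\Big|\le\Gamma\|\Sq(f)\|_{q_1}\|\Sq(g)\|_{q_2},\qquad\Gamma\coloneqq CD^\eps\prod_{i\ne1,2}|E_i|^{1/q_i}.
\]

We convert this into a weighted bound by the minimax argument of Maurey and Rubio de Francia \cite[Chapter~VI]{GR}. Consider the pairs $(u,u')$ of nonnegative functions on $\Z^k\times[D]$ in the unit balls of $L^{(q_1/2)'}$ and $L^{(q_2/2)'}$. They form a weakly compact convex set. The continuous affine functions
\[
(u,u')\longmapsto\frac\Gamma2\sum_j\int(uf_j^2+u'g_j^2)-\sum_j\int b_{v,t_j}(f_j(v),g_j(v))\,dv
\]
form a convex cone, and each has a nonnegative maximum. By the minimax theorem, there is one pair $(u,u')$ at which all of them are nonnegative. Test with functions supported at a single $v$, and rescale. This gives, for all $v,t,f,g$,
\begin{equation}\label{eq:weights}
|b_{v,t}(f,g)|\le\Gamma\,\big(u(v)\cdot f^2\big)^{1/2}\big(u'(v)\cdot g^2\big)^{1/2}.
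\end{equation}
Here and below, powers and products of vectors are taken coordinatewise.

\smallskip\noindent\textbf{Step 5. Conclusion.}
Put $w(t)=1+\max_{t'<t}\E^1_{t'}u$. This weight is nondecreasing in $t$ and is fixed by $\E^1_{t-1}$. By \eqref{eq:reg}, $\E_t^1u\le2^dw(t)$. Define matrices $H(t)$ by $f\cdot H(t)g=b_{v,t}(w(t)^{-1/2}f,g)$. Then
\begin{equation}\label{eq:Lprime}
\Lambda'=\sum_t\big\langle w(t)^{1/2}dX_1(t),\,\Delta_t^1(H(t)U(t-1))\big\rangle.
\end{equation}
By the inequalities of Doob and Burkholder, and since $|E_1|\le1$,
\begin{equation}\label{eq:first}
\sum_t\|w(t)^{1/2}dX_1(t)\|_2^2\lesssim|E_1|+|E_1|^{2/q_1}\lesssim|E_1|^{2/q_1}.
\end{equation}

To the second factor in \eqref{eq:Lprime} we apply Lemma~\ref{lem:energy}, with $G=F_2$ and $A=2D^k$. Since $w^{-1/2}$ is monotone and at most $1$, the bounds \eqref{eq:prod} and \eqref{eq:V1} give $\|\V^1(H)\|_1\lesssim D^{k+1}2^m$. So the error term in the lemma is $O(R^{-2})$ if $C'$ is large enough.

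Off the reset set, $\hat U(t)=U(t)$. On it, $U(t)=0$ and $\hat U(t)=dX_2^\flat(t)$. So the main term in the lemma is $\sum_t\|\E_t^1(H(t)\,dX_2^\flat(t))\|_2^2$. For a unit vector $f\in\R^D$, \eqref{eq:weights} and the Cauchy--Schwarz inequality give
\begin{align*}
\big|f\cdot\E_t^1(H(t)\,dX_2^\flat(t))\big|^2
&\le\Gamma^2\Big(\frac{\E_t^1u}{w(t)}\cdot f^2\Big)\,\E_t^1\big(u'\cdot dX_2^\flat(t)^2\big)\\
&\le2^d\,\Gamma^2\,\E_t^1\big(u'\cdot dX_2^\flat(t)^2\big).
\end{align*}
By \eqref{eq:flat}, the main term is therefore $O(\Gamma^2|E_2|^{2/q_2})$. Together with \eqref{eq:Lprime} and \eqref{eq:first}, this yields
\[
|\Lambda'|\lesssim\Gamma|E_1|^{1/q_1}|E_2|^{1/q_2}+1/R.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:para}}
Splitting into real and imaginary parts, we may assume that everything is real. Write $M_i=\E^iF_i$ and
\[
\mathcal T(F_1,\dots,F_k)=\V^r\big(\PS B(dM_1,M_2^-,\dots,M_k^-)\big).
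\]
We first show that $\|\mathcal T(F)\|_p\lesssim D^\eps\prod_i\|F_i\|_{p_i}$. We shall use repeatedly that changing the reciprocals of the exponents by $O(\delta)$ changes the norm of $B$ by a factor $D^{O(\delta)}$.

\smallskip\noindent\textbf{Step 1. Large exponents.}
Suppose that all $p_i>2$ and that $p>1$. Let $(1/q_i)_{i=0}^k$ have sum $1$ and lie within $\delta$ of $(1/p',1/p_1,\dots,1/p_k)$. Given sets $E_i$, increase $1/q_i$ by $\delta$ for a smallest set, and decrease it by $\delta$ for a largest set. Apply Proposition~\ref{prop:rest} with these new exponents and with $\eps=\delta$. The change gains a factor $R^{-\delta}$, so the resulting bound is $O_\delta(D^{O(\delta)}\prod_i|E_i|^{1/q_i})$.

Take for $E_0$ a superlevel set of $\mathcal T(F)$ and use \eqref{eq:lin}. We obtain restricted weak type estimates, with constant $O_\delta(D^{O(\delta)})$, for all H\"older exponents near the given ones. The multilinear Marcinkiewicz theorem \cite[Section~7.2]{Gra} gives the strong type bound.

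\smallskip\noindent\textbf{Step 2. Lowering the exponents.}
In general, choose $q_i>\max(p_i,2)$, so that $1/q\coloneqq\sum_{i=1}^k1/q_i<1$. If $D>1$, we can and do take $q_i=(1+\delta)p_i$. By Step~1, the operator $|\mathcal T(F)|_q$ is bounded from $\prod_iL^{q_i}(\Z^k;\ell^{q_i}_D)$ to $L^q(\Z^k)$, with norm $O_\delta(D^{O(\delta)})$. We keep the inner spaces fixed, and lower the outer exponents by the fiberwise decomposition of \cite{Bern}.

Suppose that a weak type bound holds, with constant $1$ after scaling, for outer exponents $a_1,\dots,a_k,a$ in H\"older relation. Fix $j$, and put $1/\tilde a=1+\sum_{i\ne j}1/a_i$. Normalize $F_j$ in $L^1$ and the other $F_i$ in $L^{a_i}$, and let $\gamma>0$. On each line in direction $e_j$, select the maximal dyadic intervals on which the mean of $|F_j|_{q_j}$ exceeds $\gamma^{\tilde a}$. Let $G$ be obtained by averaging $F_j$ on these intervals.

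The selected intervals have total measure at most $\gamma^{-\tilde a}$. Outside them, $\E^j_tF_j=\E^j_tG$ for all $t$. Also $|G|_{q_j}\le2\gamma^{\tilde a}$, and $G$ has $L^1$ norm at most $1$. Hence
\[
\#\{|\mathcal T(F)|_q>\gamma\}\lesssim\gamma^{-\tilde a}+\gamma^{-a}\gamma^{a\tilde a(1-1/a_j)}=2\gamma^{-\tilde a}.
\]
So the weak type bound persists when $a_j$ is replaced by $1$. By iteration, it holds for all choices $a_i\in\{1,q_i\}$. Marcinkiewicz interpolation gives the strong type bound with outer exponents $p_i$. Changing the inner exponents to $p_i$ and $p$ costs $D^{O(\delta)}$.

\smallskip\noindent\textbf{Step 3. Perturbations.}
Put $R_i=X_i-M_i$. The square functions of $dX_1$, $dM_i$ and $X_i-M_i^-$, and the $\rho$-variations of $X_i$ and $M_i$, are controlled by the corresponding factors on the right side of the theorem. By \eqref{eq:diag}, we may therefore replace $X_i$ by $M_i^-$ for $i\ge2$.

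The part of $dX_1$ coming from $dM_1$ gives $\mathcal T(F)$. For the other part, put $\beta=B(R_1,M_2,\dots,M_k)$. Then
\[
B(dR_1,M_2^-,\dots,M_k^-)=d\beta-\big(B(R_1,M_2,\dots,M_k)-B(R_1,M_2^-,\dots,M_k^-)\big).
\]
The first term is handled by $\V^r(\PS d\beta)\lesssim\Sq(\beta)$ and \eqref{eq:sq}. The second is a sum of expressions containing $R_1$ and some $dM_i$, and is handled by \eqref{eq:diag}. \qed

\section{The circle method: proof of Theorem~\ref{thm:Z}}

We may assume that the $f_i$ are finitely supported, with $\|f_i\|_{p_i}=1$, and that only finitely many $\kappa_s$ are nonzero. Fix an even integer $p_*$ so large that all input exponents used below lie in $[p_*',p_*]$. Put
\[
C_0=4k(d_k+p_*),\qquad\alpha=(100C_0)^{-1},\qquad u=u(s)=\lfloor\alpha s\rfloor-1.
\]
Each $H^s$ is bounded, so we may discard finitely many scales and assume that $u(s)\ge6d_k+4$. Let
\[
\eta^i_{s,j}(\xi)=\eta(2^{d_is-j}\xi),\qquad j\in\Z.
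\]
For $\theta\in(\Q/\Z)^k$ with common denominator $q$, let $G(\theta)=q^{-1}\sum_{n=1}^qe(\sum_i\theta_iP_i(n))$.

\subsection{Minor arcs and the major arc approximation}

\begin{lemma}\label{lem:res}
Let $\theta\in(\Q/\Z)^k$ have common denominator $q$. Suppose that $g_i$ has spectrum, in the $i$-th variable, within $\lambda_i\le1/10$ of $\theta_i$. For $y\in\R$, let $g_i^y$ be obtained from $g_i$ by applying the multiplier $e((\xi_i-\theta_i)y)$. Let $w$ be compactly supported and of bounded variation. Then the $\ell^p$ norm of
\[
\sum_nw(n)\prod_ig_i(x-P_i(n)e_i)-G(\theta)\int w(t)\prod_ig_i^{P_i(t)}(x)\,dt
\]
is at most $Cq\big(\operatorname{Var}w+\sum_i\lambda_i\int|wP_i'|\big)\prod_i\|g_i\|_{p_i}$.
\end{lemma}

\begin{proof}
We have $\|g_i^y\|_{p_i}\lesssim\|g_i\|_{p_i}$ and $\|\partial_yg_i^y\|_{p_i}\lesssim\lambda_i\|g_i\|_{p_i}$. For integers $y$, we have $g_i(x-ye_i)=e(\theta_iy)g_i^y(x)$. So the sum equals $\sum_ne(\sum_i\theta_iP_i(n))\Phi(n)$, where $\Phi(t)=w(t)\prod_ig_i^{P_i(t)}\in\ell^p$. On each residue class modulo $q$, the sum of $\Phi$ differs from $q^{-1}\int\Phi$ by $O(\operatorname{Var}\Phi)$.
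\end{proof}

By partial summation, $H^s$ is a linear combination of the averages $A_N$ along $P_i(n)$ and along $P_i(-n)$, with $2^{s-3}\le N\le2^s$. The coefficients have total mass $O(1)$. So Theorem~\ref{thm:weyl} applies to $H^s$.

Using it with $Q=2^{u/2}$, together with Theorem~\ref{thm:IW}, we may replace each $f_i$ in $H^s(f)$ by $T_i^{\mathcal R_{\le2^u}}[\eta^i_{s,u}]f_i$. The error is $O(2^{-cs})$ in $\ell^p$. Lemma~\ref{lem:res}, applied to each of the at most $4^{ku}$ tuples $\theta$, then gives
\begin{equation}\label{eq:major}
H^s(f)=\int\kappa_s(t)\sum_{\theta\in(\mathcal R_{\le2^u})^k}G(\theta)\prod_iT_i^{\theta_i}\big[e(\cdot\,P_i(2^st))\,\eta^i_{s,u}\big]f_i\,dt+O_{\ell^p}(2^{-cs}).
\end{equation}
The errors are summable in $s$, and we discard them.

\subsection{The arithmetic operator}
Let $\Sigma_l$ be the set of reduced fractions with denominator in $(2^{l-1},2^l]$, so that $\#\Sigma_l\le4^l$. Fix integers $l_1,\dots,l_k\ge0$. Put $l=\max_il_i$ and $L=2^{C_0(l+1)}$, and define
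\[
\G(g_1,\dots,g_k)=\sum_{\theta\in\Sigma_{l_1}\times\dots\times\Sigma_{l_k}}G(\theta)\prod_iT_i^{\theta_i}[\eta(L\,\cdot)]g_i.
\]
This operator has the form
\begin{equation}\label{eq:kernel}
\G(g)(x)=\sum_{y\in\Z^k}\mathsf k(y)\prod_ig_i(x-y_ie_i),\qquad\sum_y|\mathsf k(y)|(1+|y|/L)\lesssim4^{kl}.
\end{equation}
The same formula defines an operator on $(\Z/W\Z)^k$, for every positive integer $W$.

\begin{lemma}\label{lem:G}
Let $Y$ be $\Z^k$ or $(\Z/W\Z)^k$, and let the exponents be admissible. There are $c>0$ and $\rho>2$, independent of $l_1,\dots,l_k$ and $W$, with the following property. The inequalities \eqref{eq:diag} and \eqref{eq:short}, the latter for $T\lesssim4^l$, hold with $[D]$ replaced by $Y$, with $B$ replaced by $\G$, and with the constant $O(2^{-cl})$. If $\min_ip_i\ge2$, the same is true of Theorem~\ref{thm:para}.
\end{lemma}

\begin{proof}
We first show that $\G$ has norm $O(2^{-cl})$ on $\Z^k$. This is the way the arithmetic gain is obtained in \cite{KMPWW}. We may assume that $l\ge1$. Let $N=2^{4k(l+1)}$, so that $L\ge N^{d_k+1}$. For normalized $g_i$, put $\tilde g_i=T_i^{\Sigma_{l_i}}[\eta(L\,\cdot)]g_i$.

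Apply Lemma~\ref{lem:res} with $w=N^{-1}\ind{(0,N]}$ and $\lambda_i=1/L$. Removing the shifts $P_i(t)$ costs a further $O(N^{d_k}/L)$ for each $\theta$. Thus
\[
\|\G(g)-A_N(\tilde g)\|_p\lesssim8^{kl}/N\le2^{-kl}.
\]
If $l_i=l$, then the spectrum of $\tilde g_i$ has distance at least $4^{-l}$ from $\mathcal R_{\le2^{l-1}}$. So Theorem~\ref{thm:weyl}, with $Q=2^{l-1}$, and Theorem~\ref{thm:IW} give $\|A_N(\tilde g)\|_p\lesssim2^{-cl}$. The resulting bound for $\G$ passes to $(\Z/W\Z)^k$ by truncating periodic functions to large cubes.

Let $R_\nu=2^\nu8^{kl}L$, and write $\G=\sum_{\nu\ge0}\G_\nu$. Here the kernel of $\G_0$ is the restriction of $\mathsf k$ to $|y|\le R_0$, and for $\nu\ge1$ the kernel of $\G_\nu$ is its restriction to $R_{\nu-1}<|y|\le R_\nu$. By \eqref{eq:kernel} and the bound just proved, $\|\G_\nu\|\lesssim2^{-\nu-cl}$ for all $\nu\ge0$.

Partition $Y$ into boxes with sides between $R_\nu$ and $2R_\nu$, using a single box if $Y$ is smaller. On each box, $\G_\nu(g)$ depends only on the values of the $g_i$ in an enlarged box with $D\lesssim R_\nu^k$ points. The enlarged boxes have bounded overlap. Apply the results of Section~\ref{sec:para} on each box, and sum by H\"older's inequality. The total constant is at most
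\[
C\sum_{\nu\ge0}2^{-\nu-cl}(4^lR_\nu^k)^\eps\lesssim2^{-cl/2}
\]
if $\eps$ is small, because $R_0=2^{O(l+1)}$.
\end{proof}

\subsection{Model operators}
For $j\in\Z$ and $|t|\le1$, put
\[
\phi^i_{s,j,t}(\xi)=\big(e(\xi P_i(2^st))-\ind{j\le0}\big)\big(\eta^i_{s,j}-\eta^i_{s,j-1}\big)(\xi).
\]
This function is supported where $2^{j-3}\le2^{d_is}|\xi|\le2^{j-1}$, and
\begin{equation}\label{eq:decomp}
e(\cdot\,P_i(2^st))\,\eta^i_{s,u}=\eta^i_{s,0}+\sum_{j\le u}\phi^i_{s,j,t}.
\end{equation}
For $j\le0$, the multiplier $\phi^i_{s,j,t}$ is $2^j$ times a normalized annular bump. For $j>0$, its kernel is a standard Littlewood--Paley kernel translated by $O(2^j)$ times its width. A sum of the latter kernels over $s$, with bounded coefficients, has a bounded multiplier and satisfies H\"ormander's condition with constant $O(1+j)$. So Calder\'on--Zygmund theory gives, for $1<q<\infty$ and $|\epsilon_s|\le1$,
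\begin{equation}\label{eq:LP}
\Big\|\sum_s\epsilon_s\phi^i_{s,j,t}\Big\|_{M^q}\lesssim a_j,\qquad a_j\coloneqq\begin{cases}2^j,&j\le0,\\1+j,&j>0.\end{cases}
\end{equation}

Insert \eqref{eq:decomp} into \eqref{eq:major}, and split the denominators dyadically. The terms containing no factor $\phi$ vanish, because $\int\kappa_s=0$. The other terms are indexed by $l_1,\dots,l_k$, a nonempty set $S\subseteq[k]$, and integers $(j_i)_{i\in S}$. They are
\[
M_s=\int\kappa_s(t)\,\G(g_{1,s,t},\dots,g_{k,s,t})\,dt,\qquad
g_{i,s,t}=\begin{cases}T_i^{\Sigma_{l_i}}[\phi^i_{s,j_i,t}]f_i,&i\in S,\\[2pt]X_i(s)\coloneqq T_i^{\Sigma_{l_i}}[\eta^i_{s,0}]f_i,&i\notin S.\end{cases}
\]
Such a term occurs for
\[
s\ge s_0\coloneqq\alpha^{-1}(1+\max(l,j^+)),\qquad j^+\coloneqq\max(0,\max_{i\in S}j_i).
\]
In this range, $\eta(L\,\cdot)=1$ on the supports of all the multipliers above, which justifies the appearance of $\G$. Theorem~\ref{thm:Z} follows by summation once we prove
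\begin{equation}\label{eq:goal}
\|\V^r(\PS M)\|_p\lesssim2^{-c(l+\sum_{i\in S}|j_i|)}.
\end{equation}

Put $W=(2^{l+1})!$ and $s_1=\max(s_0,10\lceil\log_2W\rceil)$. We call the scales $s_0\le s<s_1$ \emph{small}; there are $O(4^l)$ of them. The scales $s\ge s_1$ are \emph{large}. At large scales, all our multipliers are supported in $\{|\xi|\le(4WL)^{-1}\}$.

To treat large scales, we write $x=Wv+z$ with $v\in\Z^k$ and $z\in\{0,\dots,W-1\}^k$. Let $\widetilde T_i[\mathfrak m]$ be the operator with multiplier $\mathfrak m(\cdot/W)$ in the variable $v_i$. In the variable $x_i$, it has the multiplier $\sum_{b\bmod W}\mathfrak m(\xi-b/W)$. Hence, for $\mathfrak m$ with the support just described,
\begin{equation}\label{eq:W}
T_i^{\Sigma_{l_i}}[\mathfrak m]f_i=\widetilde T_i[\mathfrak m]F_i,\qquad F_i\coloneqq T_i^{\Sigma_{l_i}}[\eta(WL\,\cdot)]f_i.
\end{equation}
Theorem~\ref{thm:IW} gives $\|F_i\|_{p_i}\lesssim2^{\eps l}$. By \eqref{eq:JSW}, the sequence $\widetilde T_i[\eta^i_{s,0}]F_i$ differs from the dyadic martingale of $F_i$ in the variable $v_i$, at the lengths $2^{d_is-\lfloor\log_2W\rfloor}$, by a sequence whose square function has norm $O(\|F_i\|_{p_i})$.

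In particular, for every $\rho>2$,
\begin{equation}\label{eq:Xvar}
\|\V^\rho(X_i(s):s\ge s_0)\|_{p_i}\lesssim2^{\eps l}.
\end{equation}
At large scales this follows from L\'epingle's inequality. At small scales it follows from \eqref{eq:RM}, Mikhlin's theorem and Theorem~\ref{thm:IW}.

\subsection{Major arcs: at least two cancellative factors}
Let $\#S\ge2$. By \eqref{eq:LP}, Theorem~\ref{thm:IW} and Khintchine's inequality,
\[
\|\Sq(g_{i,s,t}:s\ge s_0)\|_{p_i}\lesssim2^{\eps l}a_{j_i},\qquad i\in S.
\]
For each fixed $t$, absorb $\kappa_s(t)$ into one of these factors, and apply \eqref{eq:diag} in the form given by Lemma~\ref{lem:G}. With \eqref{eq:Xvar}, we get
\begin{equation}\label{eq:low}
\|\V^r(\PS M)\|_p\lesssim2^{-cl}\prod_{i\in S}a_{j_i}.
\end{equation}
We shall also prove that
\begin{equation}\label{eq:high}
\Big\|\sum_s|M_s|\Big\|_p\lesssim4^{kl}\,2^{-c\sum_{i\in S}|j_i|}.
\end{equation}
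Using \eqref{eq:high} when $j^+\ge Cl$, and \eqref{eq:low} otherwise, gives \eqref{eq:goal}.

To prove \eqref{eq:high}, treat each $\theta$ in the definition of $\G$ separately, and modulate the $f_i$ so that $\theta=0$. The factors with $i\notin S$ are dominated by Hardy--Littlewood maximal functions. So it suffices to show that
\begin{equation}\label{eq:J}
\Big\|\sum_{s\ge s_0}|J_s|\Big\|_q\lesssim2^{-c\sum_{i\in S}|j_i|}\prod_{i\in S}\|f_i\|_{p_i},\qquad J_s\coloneqq\int\kappa_s(t)\prod_{i\in S}T_i[\phi^i_{s,j_i,t}]f_i\,dt,
\end{equation}
where $1/q=\sum_{i\in S}1/p_i$. By \eqref{eq:LP} and H\"older's inequality, this holds for all admissible exponents with the constant $\prod_{i\in S}a_{j_i}$. By multilinear complex interpolation, it is therefore enough to obtain the constant $2^{-cj^+}$ when $j^+$ is large, $q=1$, and $p_i=\#S$ for all $i\in S$.

Put $h_{i,s}=T_i[\eta^i_{s,j_i}-\eta^i_{s,j_i-1}]f_i$. Expanding the definition of $\phi$ writes $J_s$ as a signed sum of the terms
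\[
\prod_{i\in S\setminus S'}h_{i,s}\int\kappa_s(t)\prod_{i\in S'}h_{i,s}^{P_i(2^st)}\,dt,
\]
where $S'\subseteq S$ contains every $i$ with $j_i>0$. By Lemma~\ref{lem:res}, the integral differs from the operator $H^s$ for the subfamily $(P_i)_{i\in S'}$ by an operator of norm $O(2^{-s/2})$.

If $j_i=j^+$, then the spectrum of $h_{i,s}$ avoids the arcs in Theorem~\ref{thm:weyl} for $Q=2^{j^+/2}$ and $2^{s-3}\le N\le2^s$. Apply that theorem in the variables indexed by $S'$, and H\"older's inequality in the others. We obtain
\[
\|J_s\|_1\lesssim2^{-cj^+}\prod_{i\in S}\|h_{i,s}\|_{\#S}.
\]
Since $\#S\ge2$, we have $\sum_s\|h_{i,s}\|_{\#S}^{\#S}\lesssim\|f_i\|_{\#S}^{\#S}$. Summing in $s$ by H\"older's inequality completes the proof of \eqref{eq:J}.

\subsection{Major arcs: one cancellative factor}
The order of the degrees plays no role in what follows, so we may relabel and assume that $S=\{1\}$. Write $j=j_1$. Then
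\[
M_s=\G\big(T_1^{\Sigma_{l_1}}[\psi_s]f_1,X_2(s),\dots,X_k(s)\big),\qquad\psi_s\coloneqq\int\kappa_s(t)\,\phi^1_{s,j,t}\,dt.
\]
For $j>0$, van der Corput's lemma gives $\|\psi_s\|_\infty\lesssim2^{-j/d_1}$, and the supports of the $\psi_s$ have bounded overlap. Interpolating the resulting $M^2$ bound with \eqref{eq:LP}, we find, for all $j\in\Z$ and $1<q<\infty$,
\begin{equation}\label{eq:psi}
\Big\|\sum_s\epsilon_s\psi_s\Big\|_{M^q}\lesssim2^{-c|j|},\qquad|\epsilon_s|\le1.
\end{equation}

\smallskip\noindent\textbf{Step 1. Small scales.}
By \eqref{eq:RM}, \eqref{eq:psi} and Theorem~\ref{thm:IW}, the partial sums of $T_1^{\Sigma_{l_1}}[\psi_s]f_1$ over the small scales have $\V^2$ norm $O(2^{\eps l-c|j|})$ in $\ell^{p_1}$. So \eqref{eq:short}, in the form given by Lemma~\ref{lem:G}, and \eqref{eq:Xvar} prove \eqref{eq:goal} for these scales. From now on we set $\psi_s=0$ for $s<s_1$.

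\smallskip\noindent\textbf{Step 2. The first factor as a martingale difference.}
For any function $F$, put $Z(s)=\sum_{s'\ge s}\widetilde T_1[\psi_{s'}]F$ and $F'=Z(s_1)$. By the support properties,
\[
\sum_{s'\ge s}\psi_{s'}-\eta^1_{s,0}\sum_{s'}\psi_{s'}=\sum_{|n|\le|j|+3}\big(\ind{n\ge0}-\eta^1_{s,0}\big)\psi_{s+n}.
\]
Hence \eqref{eq:psi}, transferred to $\Z$, and the inequalities of Khintchine and Fefferman--Stein give
\[
\|F'\|_{p_1}+\big\|\Sq\big(Z(s)-\widetilde T_1[\eta^1_{s,0}]F':s\ge s_1\big)\big\|_{p_1}\lesssim(1+|j|)\,2^{-c|j|}\|F\|_{p_1}.
\]
By \eqref{eq:JSW}, the same bound holds with the dyadic martingale of $F'$ in place of $\widetilde T_1[\eta^1_{s,0}]F'$. Now list the finitely many relevant scales in decreasing order. In the variable $v$, the sequences $Z$ and $(\widetilde T_i[\eta^i_{s,0}]F_i)_s$ then have the form required in Theorem~\ref{thm:para}, and the increments of $Z$ are the functions $\widetilde T_1[\psi_s]F$.

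\smallskip\noindent\textbf{Step 3. A bound for all exponents.}
For $n\in[W]$, put
\[
F_i^n=\sum_{\theta\in\Sigma_{l_i}}e(\theta P_i(n))\,T_i^\theta[\eta(WL\,\cdot)]f_i.
\]
This is a translate of $T_i^{\Sigma_{l_i}}[e(-\cdot\,P_i(n))\,\eta(WL\,\cdot)]f_i$. So $\|F_i^n\|_{p_i}\lesssim2^{\eps l}$ by Theorem~\ref{thm:IW}. Writing $G(\theta)$ as an average over $n\in[W]$, we get the identity
\[
M_s=\frac1W\sum_{n=1}^W\widetilde T_1[\psi_s]F_1^n\,\prod_{i=2}^k\widetilde T_i[\eta^i_{s,0}]F_i^n.
\]
For each $n$ and $z$, apply Theorem~\ref{thm:para} with $D=1$, using Step~2. Then use H\"older's inequality in $z$ and the triangle inequality in $n$. For all admissible exponents, this gives
\begin{equation}\label{eq:nogain}
\|\V^r(\PS M)\|_p\lesssim2^{\eps l}\,2^{-c|j|}.
\end{equation}

\smallskip\noindent\textbf{Step 4. The arithmetic gain.}
Now let $p=1$ and $p_1=\dots=p_k=k$. Let $\G^W$ be the operator \eqref{eq:kernel}, acting in the variable $z\in(\Z/W\Z)^k$ with $v$ fixed. We compare it with $\G$.

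The cyclic shift by $y_ie_i$ differs from the true shift by a translation $bWe_i$. For fixed $y_i$, the integer $b$ takes at most two values, and $|b|W\le|y_i|+W$. By Bernstein's inequality, applied to each frequency in $\Sigma_{l_i}$, such a translation changes the $i$-th argument of $\G$ in $M_s$ by $O(4^l|b|W2^{u-s})$ in $\ell^{p_i}$. By \eqref{eq:kernel}, replacing $\G$ by $\G^W$ therefore changes $M_s$ by
\[
O\big(16^{kl}(L+W)2^{u-s}\big)=O(2^{-s/2})
\]
in $\ell^1$. The sum of these errors over $s\ge s_1$ is $O(2^{-l})$.

By \eqref{eq:W}, what remains is
\[
\G^W\big(\widetilde T_1[\psi_s]F_1,\widetilde T_2[\eta^2_{s,0}]F_2,\dots,\widetilde T_k[\eta^k_{s,0}]F_k\big).
\]
Apply Theorem~\ref{thm:para} in the form given by Lemma~\ref{lem:G}, with $Y=(\Z/W\Z)^k$, and use Step~2. We obtain
\begin{equation}\label{eq:gain}
\|\V^r(\PS M)\|_1\lesssim2^{-cl}.
\end{equation}

\smallskip\noindent\textbf{Step 5. Interpolation.}
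Every admissible vector $(1/p_1,\dots,1/p_k)$ is a proper convex combination of $(1/k,\dots,1/k)$ and an admissible vector. The map $f\mapsto\PS M$ is multilinear, with values in the Banach space $\ell^p(\V^r)$. Complex interpolation between \eqref{eq:gain} and \eqref{eq:nogain}, with $\eps$ small, gives \eqref{eq:goal} for the large scales.

This completes the proof of Theorem~\ref{thm:Z}, and with it the proof of Theorem~\ref{thm:main}. \qed

\end{document}
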